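# Universality for multi-matrix models at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a random real symmetric or complex Hermitian matrix of bounded norm has GOE/GUE local statistics at every bulk energy as soon as its potential has bounded Hessian. No independence, invariance, convexity or smallness is assumed. This gives fixed-energy bulk universality for all confining polynomial multi-matrix models, including the Hermitian two-matrix model with general potentials. For uniformly convex multi-matrix models we also prove Tracy–Widom fluctuations at the edges. The main step shows that such a matrix lies within $O(t^{3/2})$, in operator norm, of a matrix with an independent Gaussian component of variance $t$.

## 1. Introduction

Fix $\beta\in\{1,2\}$ and put $N=\beta n/2$. Let $\mathcal H_n$ be the space of $n\times n$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrices. Gradients and Hessians refer to the Euclidean norm $|X|^2=\operatorname{Tr}X^2$. We write $\|X\|$ for the operator norm and $\operatorname{tr}=n^{-1}\operatorname{Tr}$.

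For a self-adjoint noncommutative polynomial $V$, the *multi-matrix model* is the probability measure

$$Z_n^{-1}e^{-N\operatorname{Tr}V(X_1,\dots,X_d)}\,dX_1\cdots dX_d\quad\text{on }\mathcal H_n^d. \tag{1.1}$$

The *two-matrix model* is the case $V=V_1(X_1)+V_2(X_2)-\frac\tau2(X_1X_2+X_2X_1)$.

### 1.1 Previous results

Daems, Kuijlaars and Veys [DKV] obtained the sine and Airy kernels for non-intersecting Brownian bridges with two starting and two ending points, using a $4\times4$ Riemann–Hilbert problem. Their ensemble describes a matrix coupled to two other matrices (see Section 6). The general question is whether local statistics remain universal under such couplings.

For $d=1$ this is classical [PS, DKMVZ, BEY]. For $d\ge2$, the best results we know are the following.

* **Two-matrix model.** Duits–Kuijlaars [DK], Mo [Mo] and Duits–Kuijlaars–Mo [DKM] treat $\beta=2$ with $V_1$ even and $V_2$ an even quartic, again through a $4\times4$ Riemann–Hilbert problem. For general potentials, Guionnet [G] proved convergence of the spectral measures.
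* **General interactions.** Figalli and Guionnet [FG] proved bulk universality (for gaps, and for correlations averaged in energy) and edge universality when the interaction is sufficiently small.

Other universality results concern independent matrices [PW], entries with decaying correlations [EKS], or the edge of Brownian bridges with regular boundary data [H]. Bourgade and Huang [BH] reduce universality to microscopic loop equations, which must then be verified for each model. For (1.1) with a general potential, even the existence of a limiting spectral measure is not known.

### 1.2 Results

For $H\in\mathcal H_n$, let $\lambda_1\le\dots\le\lambda_n$ be its eigenvalues, $\mu_H$ its spectral measure, and $m_H(z)=\operatorname{tr}(H-z)^{-1}$. The letter $W$ denotes a GOE/GUE matrix, with density proportional to $e^{-N|W|^2/2}$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-D})$ for every $D$.

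**Definition.** Fix $K,R\ge1$ and a sequence $\varepsilon_n$ that is $O(n^{-D})$ for every $D$. A law $P$ on $\mathcal H_n$ is *smooth* if:

1. $P(\|H\|>R)\le\varepsilon_n$;
2. on $\{\|H\|\le R+1\}$ it has density $e^{-N\Phi}$, for some $\Phi\in C^2(\mathcal H_n)$ with $-K\le\nabla^2\Phi\le K$.

A law is *admissible* if it is within total variation distance $\varepsilon_n$ of a mixture of smooth laws.

For $F\in C_c^\infty(\mathbb R^k)$, define

$$S_F(H;E,\rho)=\sum_{i_1,\dots,i_k\text{ distinct}}F\big(n\rho(\lambda_{i_1}-E),\dots,n\rho(\lambda_{i_k}-E)\big),\qquad \mathcal S_\beta(F)=\lim_{n\to\infty}\mathbb E\,S_F(W;0,1/\pi).$$

In particular,

$$\mathcal S_2(F)=\int F(x)\det\Big[\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\Big]_{i,j\le k}dx.$$

Put

$$\eta_0=n^{-3/4},\qquad \mathbb D=\{\operatorname{Im}z\ge\eta_0\},\qquad \rho_n(E)=\pi^{-1}\operatorname{Im}m_H(E+i\eta_0).$$

**Theorem A.** *Let $H=H_n$ have admissible laws.*

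*(a) There is $C=C(K)$ such that w.o.p., for all $z,z'\in\mathbb D$,*

$$\operatorname{Im}m_H(z)\le C,\qquad |\operatorname{Im}m_H(z)-\operatorname{Im}m_H(z')|\le C(|z-z'|+\eta_0)^{1/24}.$$

*(b) For all $k$, $F\in C_c^\infty(\mathbb R^k)$ and $g\in C_c((0,\infty))$,*

$$\sup_{E\in\mathbb R}\Big|\mathbb E\Big[g(\rho_n(E))\big(S_F(H;E,\rho_n(E))-\mathcal S_\beta(F)\big)\Big]\Big|\to0 .$$

*(c) Suppose that $\mu_H$ converges weakly in probability to a deterministic measure $\mu$. Then $\mu$ has a Hölder continuous density $\rho$, and for every $E$ with $\rho(E)>0$,*

$$\mathbb E\,S_F(H;E,\rho(E))\to\mathcal S_\beta(F).$$

Part (b) is bulk universality in a form that does not presuppose a limiting density. By (a), the scale $\eta_0$ in the definition of $\rho_n$ can be replaced by any larger scale tending to zero.

Call the model (1.1) *confining* if $\max_i\|X_i\|\le R$ w.o.p. for some constant $R$.

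**Theorem B.** *In every confining model (1.1), each $X_i$ is admissible, and so satisfies Theorem A. The model is confining in each of the following cases.*

*(i) $V=\sum_ic_iX_i^{p_i}+U$, where $c_i>0$, the $p_i$ are positive even integers, and every monomial of $U$ has weight less than $1$ when $X_i$ is given weight $1/p_i$. The coefficients of $U$ are arbitrary.*

*(ii) $V$ is uniformly convex: $\nabla^2\operatorname{Tr}V\ge c_0>0$ on $\mathcal H_n^d$ for all $n$.*

**Corollary (two-matrix model).** *Let $\beta=2$ and $\tau\ne0$. Let $V_1,V_2$ be any real polynomials of even degree at least $4$ with positive leading coefficients. Then the limiting spectral measure of $X_1$ has a Hölder continuous density $\rho$. At every $E$ with $\rho(E)>0$, all rescaled correlation functions converge vaguely to those of the sine kernel.*

Indeed, case (i) applies, and the spectral measure converges by [G, Theorem 1.1].

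**Theorem C.** *Let $V$ be uniformly convex. There are deterministic numbers $e_n$ and $\gamma_n\asymp1$ such that, for every $k$, the vector*

$$\big(\gamma_nn^{2/3}(\lambda_j(X_1)-e_n)\big)_{j\le k}$$

*has the same limit law as $\big(n^{2/3}(\lambda_j(W)+2)\big)_{j\le k}$.*

Replacing $V(X)$ by $V(-X)$ gives the upper edge, so the extreme eigenvalues have Tracy–Widom fluctuations. An example is $V=\sum_iX_i^2+g\sum_{i<j}(X_i-X_j)^4$ for any $g>0$. We make no claim about edges of non-convex models, where other limits occur already for $d=1$.

### 1.3 Method

We condition on a noisy observation of $H$, as in stochastic localization [El] and in [BB]. The conditional law is nearly Gaussian, and Caffarelli's contraction theorem turns this into a coupling in operator norm. Used at all scales, the coupling yields the regularity in (a). Used at one scale $n^{-1}\ll t\ll n^{-2/3}$, it reduces (b) to a theorem on Gaussian-divisible matrices.

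The use of Gaussian-divisible matrices goes back to [J, EPRSY]. At the edge we apply the reverse heat flow of [EPRSY] to the logarithm of the density. Monotone transport was applied to multi-matrix models in [GS].

## 2. Quoted results

**(F1) Concentration** [AGZ, §§2.3, 4.4]. Consider a probability density proportional to $e^{-NU}$ on a Euclidean space, with $\nabla^2U\ge a>0$. Then $\operatorname{Var}\psi\le(Na)^{-1}\mathbb E|\nabla\psi|^2$. A real $\ell$-Lipschitz function deviates from its mean by more than $r$ with probability at most $2e^{-Nar^2/(2\ell^2)}$.

It follows that an $\ell$-Lipschitz map $\mathcal E$ into $\mathcal H_n$ satisfies

$$\mathbb P\big(\|\mathcal E-\mathbb E\mathcal E\|>8\ell/\sqrt a\big)\le2\cdot9^{2N}e^{-8N}\le2e^{-n}. \tag{2.1}$$

To see this, take a $\frac14$-net of the unit sphere with at most $9^{2N}$ points. Then $\|X\|\le2\max_u|\langle u,Xu\rangle|$ with $u$ ranging over the net, and we apply concentration with $r=4\ell/\sqrt a$.

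**(F2) Caffarelli's theorem** ([C]; this form is in [CP]). Let $e^{-U_0}$ and $e^{-U_1}$ be probability densities on a Euclidean space with $\nabla^2U_0\le a$ and $\nabla^2U_1\ge b>0$. The Brenier map from the first to the second, which is the gradient of a convex function, is $\sqrt{a/b}$-Lipschitz.

**(F3) Free convolution** [B]. Let $\nu$ be a compactly supported probability measure, $m_\nu(w)=\int(x-w)^{-1}d\nu(x)$, and $\sigma_t$ the semicircle law of variance $t$. Then $\nu\boxplus\sigma_t$ has a continuous density. Its Stieltjes transform $f$ satisfies $|f|\le t^{-1/2}$, and $f(z)$ is the unique solution in $\mathbb C_+$ of $f=m_\nu(z+tf)$. In particular,

$$w\in\mathbb C_+,\quad w-tm_\nu(w)\in\mathbb C_+\quad\Longrightarrow\quad m_\nu(w)=f(w-tm_\nu(w)). \tag{2.2}$$

**(F4) Landon–Sosoe–Yau** (a special case of [LSY, Theorem 2.2]). Let $t=n^{-18/25}$. Let $B\in\mathcal H_n$ and $E\in\mathbb R$ be deterministic, with $\|B\|+|E|\le C$ and

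$$c\le\operatorname{Im}m_B(x+i\eta)\le C\qquad\text{for }|x-E|\le n^{-1/10},\ \eta_0\le\eta\le10 .$$

Let $\tilde\rho$ be the density of $\mu_B\boxplus\sigma_t$. Then $\mathbb E\,S_F(B+\sqrt tW;E,\tilde\rho(E))\to\mathcal S_\beta(F)$, uniformly over such $B$ and $E$.

The edge analogue from the preprint [LY] is stated in Section 7 and is used only for Theorem C. Both works cover GOE and GUE, with the proofs written in GOE notation.

We also use an elementary comparison. By Weyl's inequality and the bound $|\partial_x\log(x^2+\eta^2)|\le1/\eta$,

$$\operatorname{Im}m_H(z)\le e^{\|H-H'\|/\operatorname{Im}z}\,\operatorname{Im}m_{H'}(z). \tag{2.3}$$

## 3. The hidden Gaussian component

**Proposition 1.** *Let $H$ have a smooth law $P$, with $n\ge2$, and let $0<t\le1/(2K)$. Then $H$ can be coupled with a pair $(A,W)$, where $W$ is a GOE/GUE matrix independent of $A$, so that*

$$\mathbb P\big(\|H-A-\sqrt t\,W\|>8Kt^{3/2}\big)\le2e^{-n}+2\varepsilon_n .$$

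*In particular, $\|A\|\le R+7$ w.o.p.*

*Proof.* Let $Y=H+\sqrt tW'$, where $W'$ is an independent GOE/GUE matrix. The conditional law of $H$ given $Y=y$ is

$$\pi_y(dX)\propto e^{-N|X-y|^2/(2t)}P(dX).$$

Define also, on all of $\mathcal H_n$,

$$\tilde\pi_y(dX)\propto e^{-N\Phi(X)-N|X-y|^2/(2t)}\,dX.$$

With $\theta=Kt\le\frac12$, the Hessian of $-\log\tilde\pi_y$ lies between $(1-\theta)N/t$ and $(1+\theta)N/t$.

*Step 1: replacing $\pi_y$ by $\tilde\pi_y$.* Let $\mathcal B$ and $\mathcal B'$ be the closed operator norm balls of radii $R$ and $R+1$. The two measures are proportional on $\mathcal B'$.

The function $\psi(X)=\min\{1,(R+1-\|X\|)_+\}$ is 1-Lipschitz, equals $1$ on $\mathcal B$, and vanishes off $\mathcal B'$. Since $2t/N\le1$, the Poincaré inequality gives

$$\tilde\pi_y(\mathcal B)\,\tilde\pi_y(\mathcal B'^c)\le\operatorname{Var}_{\tilde\pi_y}\psi\le\tilde\pi_y(\mathcal B'\setminus\mathcal B).$$

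Put $q=\pi_y(\mathcal B^c)$. If $q\le\frac12$, proportionality gives $\tilde\pi_y(\mathcal B'^c)\le q/(1-q)\le2q$. For $q>\frac12$ the bound $2q$ is trivial. Hence

$$d_{TV}(\pi_y,\tilde\pi_y)\le\max\{\pi_y(\mathcal B'^c),\tilde\pi_y(\mathcal B'^c)\}\le2q.$$

Averaging over $Y$ shows that $\tilde P=\mathbb E\,\tilde\pi_Y$ satisfies $d_{TV}(P,\tilde P)\le2\varepsilon_n$.

*Step 2: transport.* Let $T_y=\nabla\varphi_y$ be the Brenier map from the law of $\sqrt tW$ to $\tilde\pi_y$. It depends measurably on $y$ by stability of optimal transport. Applying (F2) to $T_y$ and to its inverse gives

$$(1+\theta)^{-1/2}\le\nabla^2\varphi_y\le(1-\theta)^{-1/2}\quad\text{a.e.}$$

So $T_y-\mathrm{id}$ is $\theta$-Lipschitz.

Take $W$ independent of $Y$. Put $\tilde H=T_Y(\sqrt tW)$, and let $A$ be the mean of $\tilde\pi_Y$. Then $\tilde H$ has law $\tilde P$. Given $Y$, the matrix $\tilde H-\sqrt tW$ is a $Kt^{3/2}$-Lipschitz function of $W$ with mean $A$. By (2.1),

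$$\mathbb P\big(\|\tilde H-A-\sqrt tW\|>8Kt^{3/2}\big)\le2e^{-n}.$$

Finally, couple $\tilde H$ maximally with a copy of $H$. The bound on $\|A\|$ follows because $\|W\|\le3$ w.o.p. ∎

## 4. Three estimates

The first estimate refines Biane's $\frac13$-Hölder bound [B] by making it invariant under scaling.

**Lemma 2.** *Let $f$ be the Stieltjes transform of $\nu\boxplus\sigma_t$, and let $M=\sup_{\mathbb C_+}\operatorname{Im}f$. Then $(\operatorname{Im}f)^3$ is $12M^2/t$-Lipschitz on $\mathbb C_+$. Moreover, for every $\eta>0$,*

$$M\le\sup_{\operatorname{Im}z\ge\eta}\operatorname{Im}f(z)+12\eta/t. \tag{4.1}$$

*Proof.* Fix $z$. Write $h=\operatorname{Im}f(z)$ and $w=z+tf(z)=a+ib$, and set

$$I(y)=\int\frac{d\nu(x)}{(x-a)^2+y^2},\qquad J=\int\frac{d\nu(x)}{|x-w|^4}.$$

Then $I(b)=h/b$, and $\theta:=tI(b)=th/b<1$. For $y\ge b$ we have $tI(y)<1$. So (2.2) applies at $a+iy$ and gives $yI(y)\le M$.

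Take $y=2Mb/h$. Then

$$\frac h{2b}\le I(b)-I(y)\le y^2J,\qquad\text{so}\qquad J\ge\frac{h^3}{8M^2b^3}.$$

Since $\operatorname{Re}(x-w)^{-2}=|x-w|^{-2}-2b^2|x-w|^{-4}$,

$$\operatorname{Re}(1-tm_\nu'(w))=1-\theta+2tb^2J\ge1-\theta+\frac{\theta h^2}{4M^2}\ge\frac{h^2}{4M^2}.$$

Now $f'(z)=m_\nu'(w)/(1-tm_\nu'(w))$ and $|m_\nu'(w)|\le1/t$. Thus $3h^2|f'(z)|\le12M^2/t$, which is the Lipschitz bound.

If $M_\eta$ denotes the supremum in (4.1), it follows that $M^3\le M_\eta^3+12M^2\eta/t\le M^2(M_\eta+12\eta/t)$. ∎

Next comes a weak local law that needs no regularity of the initial matrix.

**Lemma 3.** *Let $A$ be deterministic with $\|A\|\le R+7$, and let $0<t\le1$. Let $m=m_{A+\sqrt tW}$, and let $f$ be the Stieltjes transform of $\mu_A\boxplus\sigma_t$. Then w.o.p., uniformly in $A$ and $t$,*

$$|\operatorname{Im}m(z)-\operatorname{Im}f(z)|\le Cn^{-1/10}(1+\operatorname{Im}f(z))\quad\text{whenever }\operatorname{Im}z\ge\max(\eta_0,t^{5/4}),$$

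*where $C$ is an absolute constant.*

*Proof.* Fix such a $z$ and put $\eta=\operatorname{Im}z$. Then

$$t/\eta\le n^{3/20},\qquad (n\eta)^{-1}\le n^{-1/4},\qquad s^2:=t/(n^2\eta^3)\le n^{-7/20}.$$

Let $G=(A+\sqrt tW-z)^{-1}$ and $m_0=\mathbb Em(z)$. For a deterministic matrix $Q$, the identity $\operatorname{tr}GG^*=\operatorname{Im}m/\eta$ and (F1) give

$$|\nabla_W\operatorname{tr}QG|^2\le\frac{t\|Q\|^2\operatorname{Im}m}{n\eta^3},\qquad\operatorname{Var}(\operatorname{tr}QG)\le2s^2\|Q\|^2\operatorname{Im}m_0. \tag{4.2}$$

Gaussian integration by parts gives $\mathbb E[WG]=-\sqrt t\,\mathbb E[mG+\frac{2-\beta}nG^2]$. Put $w=z+tm_0$ and $Q=(A-w)^{-1}$. Multiplying $(A+\sqrt tW-z)G=I$ by $Q$ and taking expected traces, we obtain

$$m_0=m_A(w)+\delta,\qquad\delta=t\,\mathbb E[(m-m_0)\operatorname{tr}QG]+\frac{(2-\beta)t}n\,\mathbb E\operatorname{tr}QG^2.$$

Since $\|Q\|\le(t\operatorname{Im}m_0)^{-1}$, the bounds (4.2) yield $|\delta|\le2s^2+(n\eta)^{-1}\le3n^{-1/4}$. Hence $t|\delta|/\eta\le3n^{-1/10}$.

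We have $w-tm_A(w)=z+t\delta$, so (2.2) gives $m_0=f(z+t\delta)+\delta$. Harnack's inequality for $\operatorname{Im}f$ now proves the claim with $m_0$ in place of $m$.

By (4.2), $\sqrt{\operatorname{Im}m}$ is an $s\sqrt n$-Lipschitz function of $W$. By (F1), it is therefore within $n^{-1/10}$ of $\sqrt{\operatorname{Im}m_0}$ w.o.p. This proves the claim for fixed $z$.

Both $m$ and $f$ are $n^{3/2}$-Lipschitz on $\mathbb D$, and w.o.p. both are $O(1/n)$ for $|z|\ge n$. A union bound over a grid of mesh $n^{-3}$ finishes the proof. ∎

The last estimate gives uniform integrability, including at energies where the density is small.

**Lemma 4.** *If $H$ is admissible, then $\mathbb E(\operatorname{Im}m_H(E+i/n))^q\le C_q$ for every $q\geq 1$, uniformly in $E$ and $n$. Consequently, for fixed $L$, the number of eigenvalues within $L/n$ of $E$ has bounded moments of all orders.*

*Proof.* Since $|m_H(E+i/n)|\le n$, it suffices to treat the law $\tilde P$ from Proposition 1 with $t=1/(2K)$.

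Each density $\tilde\pi_y(X)$ becomes log-convex after multiplication by $e^{3KN|X|^2/2}$. Log-convexity is preserved by averaging over $y$ and over conjugations. The unordered eigenvalues therefore have density proportional to

$$\prod_{j<l}|\lambda_j-\lambda_l|^\beta e^{-N\phi(\lambda)},$$

where $\frac{3K}2|\lambda|^2-\phi$ is symmetric and convex. With $v_j=\partial_j\phi$, this implies

$$(v_j-v_l)(\lambda_j-\lambda_l)\le3K(\lambda_j-\lambda_l)^2\quad\text{a.e.} \tag{4.3}$$

Use the variables $x_j=n(\lambda_j-E)$, and let $p$ be their density. Put

$$w_j=(1+x_j^2)^{-1},\qquad h=\sum_j w_j,\qquad u=\sum_j w_jx_j,$$

so that $m:=m_H(E+i/n)=u+ih$. Consider the bounded vector field $\xi_j=w_j(hx_j-u)$. We have

$$\xi\cdot\nabla\log p=\frac\beta2\Big(\sum_{j\ne l}\frac{\xi_j-\xi_l}{x_j-x_l}-\sum_j\xi_jv_j\Big).$$

The divided difference equals $w_jw_l[h(1-x_jx_l)+u(x_j+x_l)]$. The sum of this expression over all $j,l$ is $h|m|^2$, and its diagonal terms contribute at most $h|m|$. By (4.3),

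$$\sum_j\xi_jv_j=\frac12\sum_{j,l}w_jw_l(x_j-x_l)(v_j-v_l)\le\frac{3K}n\,h\sum_jw_jx_j^2\le3Kh.$$

Direct differentiation gives $|\operatorname{div}\xi|\le h(1+|m|)$ and $|\xi\cdot\nabla m|\le h|m|$. Therefore, for integers $q\ge1$,

$$\operatorname{div}(|m|^{2q}p\,\xi)\ge h|m|^{2q}\Big(\frac\beta2|m|^2-C_q(1+|m|)\Big)p.$$

Integrate against dilates of a fixed cutoff function. Since $p$ is locally Lipschitz and $|m|^{2q}\xi$ is bounded, the right side has nonpositive integral. Splitting according to whether $|m|$ exceeds a large constant, and using $h\le|m|$, we get $\mathbb Eh^{2q+3}\le\mathbb E[h|m|^{2q+2}]\le C_q'$. ∎

## 5. Proof of Theorem A

Our estimates are uniform over smooth laws. Statements (a) and (b) are preserved by mixing, and $S_F=O(n^k)$. For these two parts we may therefore assume that $H$ has a smooth law. Write $h=\operatorname{Im}m_H$.

### Part (a)

Let $\eta_j=2^j\eta_0$. Let $J$ be the largest index with $\eta_J\le c_K$, where $c_K$ is a small constant.

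For each $j\le J$, apply Proposition 1 with $t_j=\eta_j^{4/5}$. Take the couplings conditionally independent given $H$, and call the resulting matrices $A_j$. Let $f_j$ be the Stieltjes transform of $\mu_{A_j}\boxplus\sigma_{t_j}$.

We have $t_j^{3/2}/\eta_j=\eta_j^{1/5}$ and $n^{-1/10}\le\eta_j^{1/8}$. By (2.3) and Lemma 3, w.o.p., for all $j\le J$,

$$|h(z)-\operatorname{Im}f_j(z)|\le C\eta_j^{1/8}(1+\operatorname{Im}f_j(z))\qquad(\operatorname{Im}z\ge\eta_j). \tag{5.1}$$

Here $C$ depends only on $K$, and we choose $c_K$ so that $Cc_K^{1/8}\le\frac12$.

*Upper bound.* Put $M_j=\sup_{\mathbb C_+}\operatorname{Im}f_j$ and $L_j=1+\sup_{\operatorname{Im}z\ge\eta_j}h(z)$. By (5.1), and by (4.1) with $\eta=\eta_{j+1}$,

$$L_j\le(1+C\eta_j^{1/8})(1+M_j),\qquad1+M_j\le\frac{L_{j+1}}{1-C\eta_j^{1/8}}+24\eta_j^{1/5}.$$

Thus $L_j\le(1+C'\eta_j^{1/8})L_{j+1}$. The sum $\sum_{j\le J}\eta_j^{1/8}$ is bounded, and $L_{J+1}\le1+1/c_K$. So all $L_j$ and $M_j$ are bounded by a constant depending only on $K$.

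*Continuity.* Lemma 2 and (5.1) now give

$$|h(z)^3-h(z')^3|\le C\eta_j^{1/8}\qquad\text{if }\operatorname{Im}z,\operatorname{Im}z'\ge\eta_j\text{ and }|z-z'|\le\eta_j. \tag{5.2}$$

Let $z,z'\in\mathbb D$. By the upper bound we may assume $|z-z'|\le\eta_J$. Let $l\ge0$ be minimal with $\eta_l\ge|z-z'|$. Apply (5.2) along the chain

$$z,\ z+i\eta_0,\ z+i\eta_1,\ \dots,\ z+i\eta_l,\ z'+i\eta_l,\ \dots,\ z'+i\eta_0,\ z'.$$

Summing gives $|h(z)^3-h(z')^3|\le C(|z-z'|+\eta_0)^{1/8}$. Since $|a-b|^3\le|a^3-b^3|$ for $a,b\ge0$, part (a) follows.

### Part (b)

Put $t=n^{-7/10}$, $t_2=n^{-18/25}$ and $t_1=t-t_2$. Then $\eta_0\ll t_2$ and $t_2\log n\ll t_1$. Apply Proposition 1 and split its Gaussian matrix into two independent parts. We obtain

$$B=A+\sqrt{t_1}W_1,\qquad H'=B+\sqrt{t_2}W_2,\qquad\|H-H'\|\le8Kn^{-21/20}\ \text{ w.o.p.}, \tag{5.3}$$

with $A,W_1,W_2$ independent. In Steps 1 and 2, all estimates hold w.o.p., with deterministic error terms that are uniform in $z$ and $E$.

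*Step 1: the spectrum of $B$.* Let $f$ and $f_1$ now denote the Stieltjes transforms of $\mu_A\boxplus\sigma_t$ and $\mu_A\boxplus\sigma_{t_1}$. By Lemma 3, (2.3) and part (a),

$$\operatorname{Im}f=h+o(1)\le C\quad\text{on }\mathbb D.$$

Integrating $|f'(z)|\le\operatorname{Im}f(z)/\operatorname{Im}z$ down from height $1$ gives $|f|\le C\log n$ on $\mathbb D$.

By (F3), $f(z)=f_1(z+t_2f(z))$. With $M=\sup_{\mathbb C_+}\operatorname{Im}f_1$, Lemma 2 gives

$$|(\operatorname{Im}f_1)^3-(\operatorname{Im}f)^3|\le CM^2t_2\log n/t_1=o(1)M^2\quad\text{on }\mathbb D.$$

Every point of $\mathbb C_+$ is within $\eta_0=o(t_1)$ of $\mathbb D$. A second use of Lemma 2 therefore gives $M^3\le C+o(1)M^2$. So $M\le C$, and $\operatorname{Im}f_1=h+o(1)$ on $\mathbb D$. By Lemma 3,

$$\operatorname{Im}m_B=h+o(1)\quad\text{on }\mathbb D. \tag{5.4}$$

*Step 2: the local density.* Let $\tilde f$ and $\tilde\rho$ be the Stieltjes transform and the density of $\mu_B\boxplus\sigma_{t_2}$. We have $\tilde f(z)=m_B(z+t_2\tilde f(z))$ and $|t_2\tilde f|\le\sqrt{t_2}$. Hence (5.4) and (a) give $\operatorname{Im}\tilde f=h+o(1)$ on $\mathbb D$.

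Since $\eta_0=o(t_2)$, Lemma 2 shows first that $\operatorname{Im}\tilde f$ is bounded on $\mathbb C_+$, and then that

$$\tilde\rho(E)=\rho_n(E)+o(1). \tag{5.5}$$

Fix $\delta>0$ and suppose $\tilde\rho(E)\ge\delta$. Then $E$ is bounded. By (a), (5.4) and (5.5), there is $c_\delta>0$ such that

$$\operatorname{Im}m_B(x+i\eta)\ge\delta\qquad\text{for }|x-E|\le n^{-1/10},\ \eta_0\le\eta\le c_\delta.$$

Since $\eta\operatorname{Im}m_B(x+i\eta)$ increases in $\eta$, a positive lower bound persists up to $\eta=10$. An upper bound follows from (5.4) and (a). Thus w.o.p., either $\tilde\rho(E)<\delta$ or $(B,E)$ satisfies the hypotheses of (F4).

*Step 3: conclusion.* The last event depends only on $B$. Choose $\delta<\min\operatorname{supp}g$, condition on $B$, and apply (F4). Uniformly in $E$,

$$\mathbb E\big[g(\tilde\rho(E))\big(S_F(H';E,\tilde\rho(E))-\mathcal S_\beta(F)\big)\big]\to0.$$

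By (5.3), w.o.p. corresponding eigenvalues of $H$ and $H'$ differ by $o(1/n)$. Together with (5.5), this shows that replacing $(H',\tilde\rho)$ by $(H,\rho_n)$ changes the integrand by at most $o(1)(1+\mathcal N)^k$ w.o.p. Here $\mathcal N$ counts the eigenvalues of $H$ within $C/n$ of $E$. Lemma 4 completes the proof.

### Part (c)

For fixed $z\in\mathbb C_+$ we have $m_H(z)\to m_\mu(z)$ in probability. By (a), $\operatorname{Im}m_\mu$ is bounded and $\frac1{24}$-Hölder on $\mathbb C_+$. Hence $\mu$ has a $\frac1{24}$-Hölder density $\rho$.

Comparing the points $E+i\eta_0$ and $E+i\eta$ in (a), for small fixed $\eta$, shows that $\rho_n(E)\to\rho(E)$ in probability. Apply (b) with $g=1$ near $\rho(E)$. The uniform integrability from Lemma 4 lets us remove $g$ and replace $\rho_n(E)$ by $\rho(E)$. ∎

## 6. Proof of Theorem B

The Hessian of a polynomial potential is bounded only on operator norm balls, so we truncate. For tuples, $\|X\|=\max_i\|X_i\|$, and $\chi(X)$ is defined componentwise.

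**Lemma 5.** *Let $\chi\in C_c^\infty(\mathbb R)$ be real. Let $\Psi$ be a smooth function with $\|\nabla\Psi\|\le C$ and $-C\le\nabla^2\Psi\le C$ on $\{\|X\|\le\sup|\chi|\}$. Then the Hessian of $\Psi\circ\chi$ is bounded everywhere, uniformly in $n$.*

*Proof.* By Duhamel's formula, the derivative of $e^{iuX}$ in a direction $Z$ has Hilbert–Schmidt norm at most $|u||Z|$. The second derivative has trace norm at most $u^2|Z|^2$. By Fourier inversion, $|D\chi[Z]|\le C|Z|$, and $D^2\chi[Z,Z]$ has trace norm at most $C|Z|^2$. Now use

$$\nabla^2(\Psi\circ\chi)[Z,Z]=\nabla^2\Psi\big[D\chi[Z],D\chi[Z]\big]+\big\langle\nabla\Psi,D^2\chi[Z,Z]\big\rangle.\qquad∎$$

By Hölder's inequality for traces, the hypothesis holds for $\operatorname{Tr}V$. It also holds for $\operatorname{Tr}V$ as a function of $X_1$ alone, when the other matrices have bounded norm.

**Admissibility.** Let $\varepsilon_n'=\mathbb P(\|X\|>R)$. By Markov's inequality, outside an event of probability $2\sqrt{\varepsilon_n'}$, the matrices $X_2,\dots,X_d$ have norm at most $R$ and

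$$\mathbb P(\|X_1\|>R\mid X_2,\dots,X_d)\le\sqrt{\varepsilon_n'}.$$

Choose $\chi$ equal to the identity on $[-R-1,R+1]$. By Lemma 5, the conditional law of $X_1$ is then smooth, with

$$\Phi(X_1)=\operatorname{Tr}V(\chi(X_1),X_2,\dots,X_d)+\text{const}.$$

So $X_1$ is admissible, and likewise each $X_i$.

**Case (i).** Norm bounds of this kind are proved by Dyson–Schwinger equations in [GM]. We include the version we need.

For $0\le q\le n$, put $a_q=1+\sum_i\operatorname{tr}X_i^{qp_i}$. For $q\ge1$, consider the vector field $\xi_i=X_i^{(q-1)p_i+1}$. The constants below do not depend on $q$ or $n$.

By Hölder's inequality, a word of weight $\omega\le q$ has normalized trace at most $a_q^{\omega/q}$ in absolute value. The derivative $\partial_\xi\operatorname{Tr}U$ involves a bounded number of words, each of weight at most $q-\epsilon$ for a fixed $\epsilon>0$. Hence

$$n^{-1}\partial_\xi\operatorname{Tr}V\ge c(a_q-1)-Ca_q^{1-\epsilon/q}\ge\tfrac c2a_q-C_1^q.$$

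With $k_i=(q-1)p_i$, we also have

$$\operatorname{div}\xi\le n^2\sum_i\sum_{l=0}^{k_i}\iint|x|^l|y|^{k_i-l}\,d\mu_{X_i}(x)\,d\mu_{X_i}(y)\le Cn^2\sum_{j=0}^{q-1}a_ja_{q-1-j}.$$

The second inequality bounds each term by the two terms obtained by rounding $l$ up and down to a multiple of $p_i$. Finally,

$$\partial_\xi a_q=\sum_iqp_i\operatorname{tr}X_i^{(2q-1)p_i}\le Cqn\,a_qa_{q-1}.$$

Put $r=n/q$. Integration by parts with the field $a_q^{r-1}\xi$ gives

$$N\,\mathbb E[a_q^{r-1}\partial_\xi\operatorname{Tr}V]=\mathbb E\big[a_q^{r-1}\operatorname{div}\xi+(r-1)a_q^{r-2}\partial_\xi a_q\big].$$

Inserting the three bounds,

$$\mathbb Ea_q^r\le\mathbb E\Big[a_q^{r-1}\Big(C^q+C\sum_{j<q}a_ja_{q-1-j}\Big)\Big].$$

Let $\alpha_q=\|a_q\|_{L^{n/q}}$, with $\alpha_0=d+1$. Hölder's inequality gives

$$\alpha_q\le C^q+C\sum_{j<q}\alpha_j\alpha_{q-1-j}.$$

The numbers $b_q=\max(\alpha_q,C^q)$ then satisfy $b_q\le2C\sum_{j<q}b_jb_{q-1-j}$. Comparison with the Catalan recursion gives $\alpha_q\le C_2^{q+1}$.

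At $q=n$ we obtain $\mathbb E\|X_i\|^{np_i}\le nC_2^{n+1}$. Markov's inequality gives $\mathbb P(\|X\|>R)\le e^{-n}$ for large $R$.

**Case (ii)** follows from the next standard lemma, which completes the proof of Theorem B.

**Lemma 6.** *Let $\Psi\in C^2(\mathcal H_n^d)$ be invariant under simultaneous conjugation, with $\nabla^2\Psi\ge a>0$ and $|\nabla\Psi(0)|\le b\sqrt n$. Under the density proportional to $e^{-N\Psi}$,*

$$\mathbb E|X|^4\le Cn^2,\qquad\mathbb P(\|X\|>R)\le2de^{-n},$$

*where $C$ and $R$ depend only on $a,b,d$.*

*Proof.* Integration by parts gives $\mathbb E\langle X,\nabla\Psi\rangle=\dim\mathcal H_n^d/N\le2dn$. Also $\langle X,\nabla\Psi\rangle\ge a|X|^2-b\sqrt n|X|$. So $\mathbb E|X|^2\le Cn$. By invariance, each $\mathbb EX_i$ is a scalar matrix, and hence has bounded norm. Now apply (F1) and (2.1). ∎

**Non-intersecting Brownian bridges.** Take $n$ such bridges of variance $1/n$ with arbitrary uniformly bounded starting and ending points. Let $D_0,D_1$ be the diagonal matrices of these points. By the Karlin–McGregor and Harish-Chandra–Itzykson–Zuber formulas, the positions at time $s\in(0,1)$ are the eigenvalues of a Hermitian matrix with density proportional to

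$$\iint\exp\Big(-\frac n{2s}|H-U_0D_0U_0^*|^2-\frac n{2(1-s)}|H-U_1D_1U_1^*|^2\Big)\,dU_0\,dU_1,$$

where the integrals are over the unitary group.

This is a mixture of smooth laws with $K=1/(s(1-s))$. So Theorem A extends the bulk limit of [DKV], in the vague sense, to arbitrary endpoints and all times. This example is special: it has a Gaussian component of order one and does not need Proposition 1.

## 7. Proof of Theorem C

We use two more quoted results.

**(F5) Rigidity** [EYY]. Let $x_1\le\dots\le x_n$ be the eigenvalues of $W$, and let $x_j^0$ be the $j/n$-quantile of $\sigma_1$. Then w.o.p., for all $j$,

$$|x_j-x_j^0|\le n^{-2/3+1/100}\min(j,n+1-j)^{-1/3}.$$

**(F6) Landon–Yau** (a special case of [LY, Theorem 2.2 and §2.1]). Let $t=n^{-1/100}$ and $\eta_*=n^{-1/2}$. Let $A$ be deterministic and of bounded norm, with eigenvalues $a_1\le\dots\le a_n$. Assume that for some $c>0$ and all $\eta_*\le\eta\le10$,

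$$\operatorname{Im}m_A(a_1+\kappa+i\eta)\asymp\begin{cases}\sqrt{\kappa+\eta},&0\le\kappa\le c,\\ \eta/\sqrt{|\kappa|+\eta},&-c\le\kappa\le0.\end{cases} \tag{7.1}$$

Define $\zeta<a_1$, $e(a)$ and $\gamma(a)$ by

$$\frac tn\sum_j\frac1{(a_j-\zeta)^2}=1,\qquad e(a)=\zeta-\frac tn\sum_j\frac1{a_j-\zeta},\qquad\gamma(a)^{-3}=\frac{t^3}n\sum_j\frac1{(a_j-\zeta)^3}. \tag{7.2}$$

The number $e(a)$ is the left edge of $\mu_A\boxplus\sigma_t$. Then $\gamma(a)\asymp1$, and $\big(\gamma(a)n^{2/3}(\lambda_j(A+\sqrt tW)-e(a))\big)_{j\le k}$ has the same limit law as $\big(n^{2/3}(x_j+2)\big)_{j\le k}$.

From now on $t=n^{-1/100}$. At this value of $t$, the error in Proposition 1 is too large. We remove it using the polynomial structure.

### Step 1: approximate backward heat flow

Let $\mathcal T$ be the class of real functions on $\mathcal H_n^d$ of the form

$$n\,P(\operatorname{tr}w_1(X),\dots,\operatorname{tr}w_l(X),1/n),$$

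where the polynomial $P$ and the words $w_j$ do not depend on $n$. On each operator norm ball, a function $\Psi\in\mathcal T$ satisfies $|\Psi|\le Cn$, $\|\nabla\Psi\|\le C$ and $-C\le\nabla^2\Psi\le C$.

The class is closed under $(\Psi,\Psi')\mapsto\langle\nabla\Psi,\nabla\Psi'\rangle$ and under $\Psi\mapsto N^{-1}\Delta\Psi$. This follows from the product rule and the identity

$$\sum_\alpha Z_\alpha QZ_\alpha=\tfrac\beta2(\operatorname{Tr}Q)I+\big(1-\tfrac\beta2\big)Q^{\mathsf T},$$

valid for an orthonormal basis $(Z_\alpha)$ of $\mathcal H_n$.

Define $\Psi^{(0)}=\operatorname{Tr}V$ and

$$(j+1)\Psi^{(j+1)}=\frac12\sum_{l=0}^j\langle\nabla\Psi^{(l)},\nabla\Psi^{(j-l)}\rangle-\frac{\Delta\Psi^{(j)}}{2N},\qquad\Psi_s=\sum_{j=0}^{300}s^j\Psi^{(j)}.$$

All $\Psi^{(j)}$ lie in $\mathcal T$. On each operator norm ball, for $0\le s\le t$,

$$e^{N\Psi_s}\Big(\partial_s+\frac\Delta{2N}\Big)e^{-N\Psi_s}=N\Big(-\partial_s\Psi_s+\frac12|\nabla\Psi_s|^2-\frac{\Delta\Psi_s}{2N}\Big)=O(n^2s^{300})=O(n^{-1}). \tag{7.3}$$

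### Step 2: convex truncation

Choose $b$ with $|\nabla\Psi_s(0)|\le b\sqrt n$ for $0\le s\le1$. Take $R$ from Lemma 6 with $a=c_0/4$. Let $\chi\in C_c^\infty(\mathbb R)$ equal the identity on $[-R-2,R+2]$. Let $\psi$ be smooth and vanish on $[-R,R]$, with $0\le\psi''\le1$ everywhere and $\psi''(x)=1$ for $|x|\ge R+\frac12$. Put

$$\hat\Psi_s(X)=\Psi_s(\chi(X))+L\sum_i\operatorname{Tr}\psi(X_i).$$

We claim that for a large constant $L$ and all large $n$,

$$c_0/4\le\nabla^2\hat\Psi_s\le C\quad\text{everywhere, for }0\le s\le t. \tag{7.4}$$

By Lemma 5, the Hessian of $\Psi_s\circ\chi$ is bounded. Let $P_i$ be the spectral projection of $X_i$ for the interval $[-R-1,R+1]$. Split a direction $Z$ orthogonally as $Z'+Z''$, with $Z_i'=P_iZ_iP_i$.

For small $u$ we have $\chi(X+uZ')=\chi(X)+uZ'$. Also $\nabla^2\Psi_s\ge c_0/2$ on the range of $\chi$, because $t\to0$. Therefore

$$\nabla^2(\Psi_s\circ\chi)[Z,Z]\ge\tfrac{c_0}2|Z'|^2-2C|Z'||Z''|-C|Z''|^2\ge\tfrac{c_0}4|Z'|^2-C'|Z''|^2.$$

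In an eigenbasis of $X_i$, the Hessian of $\operatorname{Tr}\psi(X_i)$ is

$$\sum_{j,l}\frac{\psi'(\lambda_j)-\psi'(\lambda_l)}{\lambda_j-\lambda_l}\,|(Z_i)_{jl}|^2.$$

The coefficients lie in $[0,1]$. They are at least some $c_R>0$ when $\max(|\lambda_j|,|\lambda_l|)>R+1$. So this Hessian lies between $c_R|Z_i''|^2$ and $|Z_i|^2$. Taking $L$ large proves (7.4).

### Step 3: a large Gaussian component

Put $p_s=e^{-N\hat\Psi_s}$ and $\mathcal Z_s=\int p_s$. Write

$$\Big(\partial_s+\frac\Delta{2N}\Big)p_s=r_sp_s.$$

On $\{\|X\|<R\}$ we have $\hat\Psi_s=\Psi_s$, so $|r_s|\le C/n$ there by (7.3). By (7.4) and the definition of $\hat\Psi_s$, we have $|r_s|\le Cn(n+|X|^2)$ everywhere. Lemma 6 and the Cauchy–Schwarz inequality give

$$\|r_sp_s\|_{L^1}\le C\mathcal Z_s/n.$$

The functions $p_s$ and their derivatives have Gaussian decay. Hence $\mathcal Z_s'=\int r_sp_s$, and so $\mathcal Z_s=\mathcal Z_0(1+O(1/n))$. By Duhamel's formula,

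$$\big\|e^{t\Delta/(2N)}p_t-p_0\big\|_{L^1}\le\int_0^t\|r_sp_s\|_{L^1}\,ds\le C\mathcal Z_0/n.$$

The measures $p_0/\mathcal Z_0$ and (1.1) are proportional on $\{\|X\|\le R\}$. By Lemma 6, their total variation distance is at most $2de^{-n}$.

Let $A$ be the first matrix of a tuple with density $p_t/\mathcal Z_t$, and let $W$ be independent of $A$. We have shown that

$$d_{TV}\big(\operatorname{Law}(X_1),\operatorname{Law}(A+\sqrt tW)\big)\le C/n. \tag{7.5}$$

### Step 4: the spectrum of $A$

The matrix $A$ has a conjugation-invariant density $e^{-N\Theta}$ with $c_0/4\le\nabla^2\Theta\le C$. Both bounds pass from (7.4) to the marginal: the lower one by Prékopa's theorem, and the upper one because integrals of log-convex functions are log-convex.

Let $T$ be the Brenier map from the GOE/GUE law to the law of $A$. By (F2), applied in both directions, $T$ is $C$-Lipschitz and

$$\langle T(X)-T(Y),X-Y\rangle\ge c|X-Y|^2.$$

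By uniqueness, $T$ commutes with conjugations. Conjugating by diagonal sign matrices shows that $T$ maps diagonal matrices to diagonal matrices, which we identify with vectors. Apply the two inequalities to a vector $x$ and the vector obtained by swapping its entries $j$ and $l$. This gives

$$c\le\frac{T(x)_j-T(x)_l}{x_j-x_l}\le C. \tag{7.6}$$

We may therefore realize the ordered eigenvalues of $A$ as $a=T(x)$, where $x$ is the ordered spectrum of a GOE/GUE matrix $W'$ independent of $W$. Work on the event that $x$ satisfies (F5) and $\|A\|\le R$.

By (7.6), there is an increasing, uniformly bi-Lipschitz map $\omega:\mathbb R\to\mathbb R$ with $\omega(x_j)=a_j$. For $y\in\mathbb R$ and $\eta\ge\eta_*$,

$$\operatorname{Im}m_A(\omega(y)+i\eta)\asymp\operatorname{Im}m_{W'}(y+i\eta)\asymp\operatorname{Im}m_{\sigma_1}(y+i\eta).$$

The first comparison holds term by term. The second follows as in (2.3), because $\mu_{W'}$ can be transported to $\sigma_1$ with displacement at most $\eta_*$. Since $|x_1+2|\le\eta_*$, the square-root edge of $\sigma_1$ gives (7.1). So (F6) applies conditionally on $A$.

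### Step 5: deterministic centering and scale

Let $a^0=T(x^0)$, which is deterministic. By (F5) and the Lipschitz bound on $T$,

$$\frac1n\sum_j|a_j-a_j^0|\le Cn^{-1/2}|x-x^0|\le Cn^{-99/100}. \tag{7.7}$$

By (7.6) and (F5), every vector $a'$ on the segment from $a^0$ to $a$ is ordered and satisfies $a_j'-a_1'\le C((j/n)^{2/3}+\eta_*)$. Keeping only the indices $j\le n\kappa^{3/2}$, we get

$$\frac1n\sum_j(a_j'-a_1'+\kappa)^{-2}\ge c\kappa^{-1/2}\qquad(\eta_*\le\kappa\le1).$$

The solution $\zeta$ of (7.2) therefore satisfies $a_1'-\zeta\ge ct^2$ along the whole segment. Jensen's inequality also gives $\frac1n\sum_j(a_j'-\zeta)^{-3}\ge1$. Differentiating (7.2),

$$\partial_j\zeta=\frac{(a_j'-\zeta)^{-3}}{\sum_l(a_l'-\zeta)^{-3}}\le\frac{Ct^{-6}}n,\qquad\partial_je=\frac t{n(a_j'-\zeta)^2}\le\frac{Ct^{-3}}n,\qquad|\partial_j\gamma^{-3}|\le\frac{Ct^{-11}}n.$$

With (7.7), this gives

$$|e(a)-e(a^0)|+|\gamma(a)^{-3}-\gamma(a^0)^{-3}|\le Cn^{-88/100}=o(n^{-2/3}).$$

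Set $e_n=e(a^0)$ and $\gamma_n=\gamma(a^0)$. Theorem C follows from (F6) and (7.5). ∎
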